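\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\NS}{\mathsf{NS}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
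\title[Small-time global stabilization of Navier--Stokes equations]{Small-time global stabilization of the two and three dimensional incompressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the incompressible Navier--Stokes equations in a smooth bounded domain of dimension two or three, with no-slip walls and a control supported in an arbitrary open subset. For every smooth steady state and every $T>0$ we construct a continuous, time-independent feedback law for which the closed-loop system is globally well posed in $H^1$ and every solution, whatever its initial size, equals the steady state from time $T$ on. The steady state is Lyapunov stable, and the stabilization withstands small disturbances and measurement errors.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\in\{2,3\}$, let $\Omega\subset\R^d$ be a smooth bounded domain with boundary $\Gamma$, and let $\omega\subset\Omega$ be open and nonempty. No other geometric assumption is made. We study the controlled system
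\begin{equation}\label{ns}
\begin{cases}
u_t-\Delta u+(u\cdot\nabla)u+\nabla p=f_e+1_\omega f&\text{in }\Omega,\\
\dv u=0&\text{in }\Omega,\\
u=0&\text{on }\Gamma,
\end{cases}
\end{equation}
in the spaces
\begin{gather*}
\cH:=\{y\in L^2(\Omega)^d:\ \dv y=0,\ y\cdot n=0\text{ on }\Gamma\},\\
\cV:=\cH\cap H^1_0(\Omega)^d,\qquad \cU:=L^2(\omega)^d.
\end{gather*}
The body force $f_e\in C^\infty(\overline\Omega)^d$ is given. The target $u_e\in\cV\cap C^\infty(\overline\Omega)^d$ is a steady solution of \eqref{ns} with $f=0$. It may be large and unstable, and it need not be the only steady solution. The viscosity is normalized by scaling.

By a \emph{stationary feedback law} we mean a map $U:\cV\to\cU$. The \emph{closed-loop system} is \eqref{ns} with
\begin{equation}\label{fb}
f(t)=U(u(t)-u_e).
\end{equation}
Such a controller knows the present velocity only. It has no access to the time or to the past. We write $\Phi(t;u_0)$ for the value at time $t$ of the closed-loop solution issued from $u_0$.

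\medskip
The feedback theory of \eqref{ns} is essentially local. Exponential stabilization near steady states and trajectories is proved in \cite{BaT,BRS,BT,Ray}, among many other works. Xiang \cite{X} obtained the first stabilization in small time. For $d=2$ and $u_e=0$, he built a $T$-periodic law that brings small data to rest in time $2T$, by combining a spectral inequality with the piecewise laws of Coron and Nguyen \cite{CN}. Quantitative rapid stabilization has since been extended to nonzero steady states in dimension two \cite{XXZ}, and to dimension three with disturbances \cite{CGPP}, again for small data. Global results are known for other fluid models, notably asymptotic stabilization of the planar Euler equations \cite{C99} and small-time stabilization of the viscous Burgers equation by time-varying laws \cite{CX}.

Global open-loop control of \eqref{ns} is a question of J.-L.~Lions \cite{Lions}. The published answers that we know concern manifolds without boundary \cite{CF}, Navier slip conditions \cite{C96,CMS,LSZ}, or no-slip walls with an additional small force acting everywhere \cite{CMSZ}.

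Global stabilization asks for much more than global controllability. Even in finite dimension, a controllable system may have no continuous stationary stabilizing law \cite{Bro}, which is the reason for the use of time-varying laws \cite{C95}. In dimension three there is a further difficulty. The controls that bring a large state to the target drive it through far larger states. A feedback law has to be defined at those states too, and at all states in between, and none of them may lead to a singularity. Our construction has three ingredients.
\begin{itemize}
\item \emph{A local stationary law} (Section \ref{sec-loc}). It is an infinite dimensional version of Korobov's controllability function \cite{Kor}. As in \cite{XXZ}, it comes from a linear quadratic problem and from the cost of null controls.
\item \emph{A Lipschitz family of open-loop controls} (Section \ref{sec-open}). It steers a whole ball of $\cV$ close to the target through strong solutions, and it vanishes for data near the target. We first use Coron's return method \cite{C96} and let the fluid slip on $\Gamma$. We then produce this slip at a no-slip wall by steady streaming, a classical effect of oscillating flows \cite{Nyb,Ril}. Creating new controls by fast oscillations is in the spirit of \cite{AS}.
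\item \emph{A procedure that enlarges the basin of a stationary law} (Section \ref{sec-glob}). This is the central step. It costs an arbitrarily short time and leaves the trajectories already stabilized untouched. Controllers that store the state in extra variables go back at least to \cite{CP}. Here no variable is added: a clock and a memory are written in the fluid itself, on highly oscillating fields supported in $\omega$, which the rest of the flow hardly feels.
\end{itemize}

They lead to the following two theorems, which are proved in Section \ref{sec-glob}.

\begin{theorem}[Small-time global stabilization with stationary feedback laws]\label{main}
Let $T>0$. There exists a continuous map $U:\cV\to\cU$ with $U(0)=0$, bounded on bounded sets and locally Lipschitz on $\cV\setminus\{0\}$, such that the system \eqref{ns}--\eqref{fb} has the following properties.
\begin{itemize}
\item[(i)] (Global well-posedness) For every $u_0\in\cV$ there is a unique strong solution on $[0,+\infty)$. The flow $\Phi:[0,+\infty)\times\cV\to\cV$ is continuous, and bounded sets have bounded orbits.
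\item[(ii)] ($T$ stabilization) $\Phi(t;u_0)=u_e$ for all $t\ge T$ and all $u_0\in\cV$.
\item[(iii)] (Uniform stability) For every $\delta>0$ there is $\eta>0$ such that
\[
\big(\|u_0-u_e\|_\cV\le\eta\big)\Rightarrow\big(\|\Phi(t;u_0)-u_e\|_\cV\le\delta,\ \forall\,t\ge0\big).
\]
\end{itemize}
\end{theorem}

\begin{theorem}[Robustness]\label{robust}
For the same law and all $R,\delta>0$ there are $\eta,M>0$ with the following property. Add a force $h(t)$ to \eqref{ns} and replace \eqref{fb} by $f=U(u-u_e+e(t))$, where $h,e$ are measurable and $\|h(t)\|_{L^2}+\|e(t)\|_\cV\le\eta$. Then every strong solution with $\|u(0)-u_e\|_\cV\le R$ satisfies $\|u(t)-u_e\|_\cV\le M$ at all times, and $\|u(t)-u_e\|_\cV\le\delta$ for $t\ge T$.
\end{theorem}

In particular, a feedback acting in an arbitrarily small region prevents singularities in dimension three. To our knowledge, even global asymptotic stabilization of a general steady state of \eqref{ns} was open, in both dimensions. Unlike the laws of \cite{X}, ours is not quantitative, and it is defined on $\cV$ rather than $\cH$ also when $d=2$.

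\section{Preliminary}
\subsection{Functional framework}
We refer to \cite{Tem} for the standard material of this section. The norm and scalar product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$, and $\|y\|_\cV:=\|\nabla y\|$. The ball $\cB_R:=\{\|y\|_\cV\le R\}$ is compact in $\cH$, and on it convergence in $\cH$ is the same as weak convergence in $\cV$. Let $\PP$ be the Leray projection and $A$ the Stokes operator, with orthonormal eigenbasis $(e_i)$ ordered by increasing eigenvalues. We put $X_Ny:=((y,e_i))_{i\le N}\in\R^N$ and
\[
\cQ(a,b):=(a\cdot\nabla)b+(b\cdot\nabla)a,\quad Ly:=\PP\cQ(u_e,y),\quad \cN(y):=\PP(y\cdot\nabla)y,\quad B:=\PP1_\omega .
\]
For $y=u-u_e$, system \eqref{ns} becomes
\[
\dot y=F(y)+Bf,\qquad F(y):=-Ay-Ly-\cN(y).
\]

Fix $\varrho\in C^\infty(\overline\Omega)$, positive in $\Omega$ and equal to $\dist(x,\Gamma)$ in a collar of $\Gamma$. In the collar we set $n:=\nabla\varrho$, so $n$ is the \emph{inward} normal on $\Gamma$. We shall use the Sobolev and Hardy inequalities
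\begin{equation}\label{ineq}
\begin{gathered}
\|A^{-1/4}\cN(y)\|\le C\|y\|_\cV^2,\qquad
\|\cQ(a,y)\|\le C\|a\|_{H^1}\|y\|_\cV^{1/2}\|Ay\|^{1/2},\\
\|y\|_{L^4}^2\le C\|y\|^{1/2}\|y\|_\cV^{3/2},\qquad \|y/\varrho\|\le C_H\|y\|_\cV .
\end{gathered}
\end{equation}

\subsection{Open loop systems}
A \emph{strong solution} on $[0,t]$ belongs to $C([0,t];\cV)\cap L^2(0,t;D(A))\cap H^1(0,t;\cH)$. All solutions of nonlinear equations below are strong. For $y_0\in\cV$ and $g\in L^2_{loc}([0,+\infty);\cH)$, the equation $\dot y=F(y)+g$ has a unique maximal solution, which continues as long as it stays bounded in $\cV$. For $R\ge1$ and $G\ge0$, the energy estimates give a time $\tau_*(R,G)\in(0,1]$, nonincreasing in both arguments, such that
\begin{equation}\label{short}
\|y(t)\|_\cV\le2R,\qquad \|y(t)\|\le2(\|y_0\|+Gt)\qquad\text{for }t\le\tau_*(R,G),
\end{equation}
whenever $y_0\in\cB_R$ and $\|g(t)\|\le G$.

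We also use solutions with a smooth tangential boundary value $b$. They are defined by subtracting the divergence free lift
\begin{equation}\label{lift}
\ell(b):=\dv\big(\chi\varrho\,(b\otimes n-n\otimes b)\big),\qquad \ell(b)|_\Gamma=b.
\end{equation}
Here $b$ is extended along the normals, $\chi$ is a cutoff to the collar, and $(\dv M)_i=\sum_j\partial_jM_{ij}$. If the force and $b$ are smooth, a strong solution is smooth up to the boundary for $t>0$. Its $C^k$ norms for $t\ge t_0>0$ are bounded in terms of $t_0$, of its bound in $H^1$, and of finitely many derivatives of the force and of $b$ \cite{Hey}.

The only control result that we quote is the following consequence, by duality, of the Carleman estimate in \cite[Theorem 1]{FGIP}. See also \cite[Section 1.4]{XXZ}.

\begin{proposition}[Cost of null controls]\label{cost}
There is $C>0$ such that, for all $\tau\in(0,1]$ and $y_0\in\cH$, some control with $\|f\|_{L^2(0,\tau;\cU)}\le e^{C/\tau^4}\|y_0\|$ steers the solution of
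\begin{equation}\label{oseen}
\dot y+(A+L)y=Bf,\qquad y(0)=y_0,
\end{equation}
to $y(\tau)=0$.
\end{proposition}

\subsection{Stability under weak perturbations}
\begin{lemma}\label{weak}
Let $U:\cH\to\cU$ be continuous (possibly zero) and let $g\in L^\infty(0,T;\cH)$. Let $v$ solve $\dot v=F(v)+BU(v)+g$ on $[0,T]$, and assume that on each $[0,t]$ it is the only solution with initial value $v(0)$. Let $z_k$ solve
\[
\dot z_k=F(z_k)+BU(z_k)+g+h_k\quad\text{on }[0,t_k]\subset[0,T],
\]
where $z_k(0)\rightharpoonup v(0)$ in $\cV$ and $1_{[0,t_k]}h_k\to0$ weakly-$*$ in $L^\infty(0,T;\cH)$. Then
\begin{equation}\label{follow}
\sup_{0\le t\le t_k}\big\|z_k(t)-v(t)-e^{-tA}(z_k(0)-v(0))\big\|_\cV\longrightarrow0 .
\end{equation}
\end{lemma}
Thus $z_k-v\to0$ uniformly in $\cH$, and uniformly in $\cV$ away from $t=0$. Since the $t_k$ are arbitrary, the lemma also excludes blow-up of $z_k$ on $[0,T]$ for large $k$.

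\begin{proof}
Fix $M>\sup\|v\|_\cV+\sup_k\|z_k(0)-v(0)\|_\cV$, and stop $z_k$ if its $\cV$-norm reaches $M$. By \eqref{ineq} and the compactness of $\cB_M$ in $\cH$, the functions $G_k:=1_{[0,t_k]}(\dot z_k+Az_k)$ are bounded in $L^\infty(0,T;D(A^{-1/4}))$. Hence $D_k(t):=\int_0^te^{-(t-s)A}G_k(s)\,ds$ is bounded in $C^{1/16}([0,T];D(A^{5/8}))$, and so relatively compact in $C([0,T];\cV)$.

Along a subsequence, $D_k\to D$ and $t_k\to t_*$. Put $\tilde v:=e^{-tA}v(0)+D$. Then $z_k-\tilde v\to0$ in $\cH$ uniformly on $[0,t_k]$, and we can pass to the limit in the equation. So $\tilde v$ is a solution on $[0,t_*]$, which is strong because it is continuous in $\cV$. Therefore $\tilde v=v$ on $[0,t_*]$. As this applies to every subsequence, \eqref{follow} holds for the stopped solutions. It shows that the level $M$ is not reached for large $k$.
\end{proof}

\section{Small-time local stabilization with a stationary law}\label{sec-loc}
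\begin{proposition}\label{local}
There are a bounded continuous map $U_0:\cH\to\cU$, locally Lipschitz on $\cH\setminus\{0\}$ and with $U_0(0)=0$, a neighborhood $\mathcal W$ of $0$ in $\cH$, and a continuous function $\Theta:\mathcal W\to[0,+\infty)$ vanishing only at $0$, such that
\[
\frac d{dt}\Theta(y(t))\le-\frac1{35}
\]
along every solution of $\dot y=F(y)+BU_0(y)$, while it lies in $\mathcal W\setminus\{0\}$.
\end{proposition}

\begin{proof}
Let $\varpi(\tau):=\exp(\tau^{-5})$ and $\lambda(\tau):=-\varpi'/\varpi=5\tau^{-6}$. For $0<\tau\le\tau_0$, with $\tau_0$ small, define along \eqref{oseen}
\[
\cJ_\tau(y_0):=\inf_f\int_0^\tau\varpi(\tau-t)\big(\|y(t)\|^2+\|f(t)\|^2\big)\,dt .
\]

\emph{Step 1. The value function.} Testing \eqref{oseen} with $A^{-1}y$ shows that free solutions satisfy $\int_0^1\|y\|^2\le C\|y_0\|^2_{\cV'}$. So $\|y(t_0)\|^2\le C\tau^{-1}\|y_0\|_{\cV'}^2$ at some time $t_0\le\tau/4$. Apply Proposition \ref{cost} on $[t_0,t_0+\tau/4]$. Since $\varpi(\tau/2)=\varpi(\tau)^{32}$, we get
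\begin{equation}\label{Jbound}
\cJ_\tau(y_0)\le\varpi(\tau)^{33}\|y_0\|_{\cV'}^2 .
\end{equation}
The infimum is therefore attained, and $\cJ_\tau(y)=(P_\tau y,y)$ with $P_\tau$ bounded, symmetric and nonnegative.

For fixed $\sigma<\tau$, $\cJ_\tau$ is the value of the problem on $[0,\tau-\sigma]$ with final cost $\cJ_\sigma$. After rescaling this interval to $[0,1]$, the cost is a bounded quadratic form in $(y_0,f)$, coercive in $f$ and smooth in $\tau$ in operator norm. Hence $\tau\mapsto P_\tau$ is smooth.

A trajectory of finite cost has $y(\tau)=0$, so it can be extended by zero. Moreover $\varpi(\tau-t)/\varpi(\tau)$ is nonincreasing in $\tau$. Thus $\cJ_\tau/\varpi(\tau)$ is nonincreasing, that is,
\begin{equation}\label{Jmono}
\partial_\tau\cJ_\tau\le-\lambda\cJ_\tau .
\end{equation}

Let $y_0\in D(A)$. For the optimal pair and small $h>0$, convexity gives
\[
\cJ_\tau(y_0)\ge\int_0^h\varpi(\tau-t)(\|y\|^2+\|f\|^2)\,dt+\cJ_{\tau-h}(y_0)+2(P_{\tau-h}y_0,y(h)-y_0).
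\]
Insert Duhamel's formula for $y(h)$, complete the square in $f$, divide by $h$ and let $h\to0$. This gives the Riccati inequality
\begin{equation}\label{ric}
-2(P_\tau y_0,(A+L)y_0)-\varpi^{-1}\|B^*P_\tau y_0\|^2+\varpi\|y_0\|^2\le\partial_\tau\cJ_\tau(y_0).
\end{equation}

\emph{Step 2. The law.} Let $\Lambda(\tau,y):=\varpi(\tau)^{34}(\cJ_\tau(y)+\|y\|^2)$. For $y\ne0$ it tends to $+\infty$ as $\tau\to0$, and \eqref{Jmono} gives
\begin{equation}\label{dLambda}
0<-\partial_\tau\Lambda\le35\,\varpi^{34}\big(\lambda\|y\|^2-\partial_\tau\cJ_\tau(y)\big).
\end{equation}
On $\{\Lambda(\tau_0,y)<1\}$ we set $\Theta(0):=0$, $U_0(0):=0$ and, for $y\neq0$,
\[
\Lambda(\Theta(y),y)=1,\qquad U_0(y):=-\varpi(\Theta(y))^{-1}B^*P_{\Theta(y)}y .
\]
Both maps are smooth away from $0$, and $\Theta(y)\to0$ as $y\to0$. At $\tau=\Theta(y)$ we have $\cJ_\tau(y)\le\varpi^{-34}$, so $\|P_\tau y\|\le\|P_\tau\|^{1/2}\cJ_\tau(y)^{1/2}\le C\varpi^{-1/2}$. Hence $U_0$ is bounded, and continuous at $0$.

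\emph{Step 3. Decay.} Consider a solution with $f=U_0(y)$, and freeze $\tau=\Theta(y)$. By the Cauchy--Schwarz inequality and \eqref{Jbound},
\[
|(P_\tau y,\cN(y))|\le\cJ_\tau(y)^{1/2}\cJ_\tau(\cN(y))^{1/2}\le C\varpi^{-1/2}\|y\|_\cV^2 .
\]
With \eqref{ric} and the energy estimate we obtain
\begin{align*}
2(P_\tau y,\dot y)&\le\partial_\tau\cJ_\tau(y)-\varpi(\|y\|^2+\|f\|^2)+C\varpi^{-1/2}\|y\|_\cV^2,\\
2(y,\dot y)&\le-2\|y\|_\cV^2+C\|y\|^2+\|f\|^2 .
\end{align*}
If $\tau_0$ is small, the sum is at most $\partial_\tau\cJ_\tau(y)-\lambda\|y\|^2$. Differentiating $\Lambda(\Theta(y),y)=1$ and using \eqref{dLambda} gives $\dot\Theta\le-1/35$. Finally, we extend $U_0$ to $\cH$ by multiplying it by a cutoff function of $\|y\|$.
\end{proof}

\begin{defi}[Admissible laws]
A map $U:\cH\to\cU$ is admissible if it is bounded, continuous, locally Lipschitz on $\cH\setminus\{0\}$, and equal to $U_0$ on some ball $\cB_R$, $R>0$. A $U$-solution is a solution of $\dot y=F(y)+BU(y)$. The union of the orbits of the $U$-solutions starting in a set $\mathcal K$ is denoted by $\cO_U(\mathcal K)$. We say that $U$ stabilizes $\mathcal K$ in time $T$ if all these solutions exist on $[0,T]$ and vanish at time $T$.
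\end{defi}

\begin{lemma}\label{adm}
Let $U$ be admissible.
\begin{itemize}
\item[(i)] Each $y_0\in\cV$ gives a unique maximal $U$-solution, which continues as long as it is bounded in $\cV$. A $U$-solution that reaches $0$ stays there.
\item[(ii)] For all $M,\tau,\delta>0$ there is $r>0$ such that $U$ stabilizes $\cB_M\cap\{\|y\|\le r\}$ in time $\tau$, with orbits contained in $\{\|y\|\le\delta\}$.
\item[(iii)] If $\mathcal K$ is bounded in $\cV$, closed in $\cH$, and stabilized by $U$ in time $T$, then $\cO_U(\mathcal K)$ is bounded in $\cV$ and compact in $\cH$.
\end{itemize}
\end{lemma}
\begin{proof}
For $y_0\neq0$, local existence and uniqueness follow from the contraction principle. A solution cannot leave $0$, since $\Theta$ would have to increase. Continuation holds because the force is bounded. This proves (i).

For (ii), take any sequence of data in $\cB_M$ tending to $0$ in $\cH$. By Lemma \ref{weak} with $v=0$, the solutions tend to $0$ in $C([0,\tau];\cH)$ and in $C([\tau/2,\tau];\cV)$. On $[\tau/2,\tau]$ they are eventually $U_0$-solutions with $\Theta<\tau/70$, so they vanish at time $\tau$.

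For (iii), apply Lemma \ref{weak} to weakly convergent sequences in $\mathcal K$.
\end{proof}

\section{Global steering with a Lipschitz family of controls}\label{sec-open}
\begin{proposition}\label{steer}
Let $R\ge1$, $\eta\in(0,1)$ and $0<\tau\le\tau_*(2R,0)$. There exist $r>0$, an integer $N$ and a bounded Lipschitz map $\mathbf f:\R\times\R^N\to\cU$ such that:
\begin{itemize}
\item[(i)] $\mathbf f(t,m)=0$ if $t\notin(0,\tau)$ or $|m|\le r$;
\item[(ii)] for $y_0\in\cB_R$, the solution of $\dot y=F(y)+B\mathbf f(t,X_Ny_0)$, $y(0)=y_0$, exists on $[0,\tau]$, is bounded in $\cV$ uniformly in $y_0$, and satisfies $\|y(\tau)\|\le\eta$ and $\|y(\tau)\|_\cV\le5R$.
\end{itemize}
\end{proposition}

In this section $r:=\eta/21$ and $J:=[\tau/4,\tau/2]$. We regard $y_0\in\cB_R$ as a parameter, with the compact topology induced by $\cH$. All constants are uniform in $y_0$. A function of $(t,x;y_0)$ is called \emph{regular} if it vanishes for $t\notin J$ and depends continuously on $y_0$ in $C^k_{t,x}$ for every $k$. ``Supported in $\omega$'' means supported in a fixed compact subset of $\omega$. We write
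\[
\NS(u):=u_t-\Delta u+(u\cdot\nabla)u-f_e,
\]
and $\equiv$ denotes equality up to a gradient. For $j=1,2,3$ we fix a continuous function $\chi_j(y_0)\in[0,1]$, equal to $0$ for $\|y_0\|\le(j+1)r$ and to $1$ for $\|y_0\|\ge(j+2)r$.

\begin{defi}[Steering families]
A steering family with slip $b$ is a regular pair $(f,b)$, with $f$ supported in $\omega$ and $b$ a tangent field on $\Gamma$, both zero for $\|y_0\|\le2r$, such that the solutions of
\begin{equation}\label{slip}
\NS(u)\equiv f,\qquad\dv u=0,\qquad u|_\Gamma=b,\qquad u(0)=u_e+y_0
\end{equation}
exist on $[0,\tau]$, are uniformly bounded in $H^1$, and satisfy
\begin{equation}\label{goal}
\sup_{y_0}\|u(\tau)-u_e\|<\eta,\qquad\sup_{y_0}\|u(\tau)-u_e\|_\cV<5R .
\end{equation}
\end{defi}

We shall construct a steering family whose slip is a surface gradient, and then remove the slip in finitely many steps.

\subsection{Two tools}
\begin{lemma}[Remainders]\label{rem}
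For small $\eps>0$, let $u_a\in C([0,\tau];H^1)$ be divergence free, with $u_a(0)=u_e+y_0$ and with a smooth tangential trace $b$. Let $I\subset J$ be a closed interval, and let $f$ be smooth and zero for $t\notin I$. Assume that, with $C$ independent of $\eps$:
\begin{itemize}
\item outside $I$, one has $\NS(u_a)\equiv0$, $b=0$ and $\|u_a\|_{H^1}\le C$;
\item on $I$, $u_a$ is smooth, $|u_a|+\varrho|\nabla u_a|\le C/\eps$, and $\NS(u_a)\equiv f+\cR$ with $\|\cR(t)\|\le C$;
\item for the solution $u$ of \eqref{slip}, on the part of $I$ where it exists, $w:=u-u_a$ satisfies
\begin{equation}\label{en}
\sup\|w\|^2+\int\|w\|_\cV^2\,dt\le C\eps^2 .
\end{equation}
\end{itemize}
Then, for small $\eps$, $u$ exists on $[0,\tau]$, $\sup\|w\|_\cV\le C'$ and $\|w(\tau)\|_\cV\le C'\eps$.
\end{lemma}
\begin{proof}
The remainder vanishes before $I$ and solves
\begin{equation}\label{weq}
\dot w+Aw+\PP\cQ(u_a,w)+\cN(w)=-1_I\PP\cR .
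\end{equation}
After $I$ we have $|((w\cdot\nabla)u_a,w)|\le C\|w\|^{1/2}\|w\|_\cV^{3/2}$. So Gronwall's lemma extends \eqref{en} to the whole interval of existence in $[0,\tau]$. On $I$, Hardy's inequality gives $\|\cQ(u_a,w)\|\le C\eps^{-1}\|w\|_\cV$. Testing \eqref{weq} with $Aw$ and using \eqref{ineq}, we find for $Y:=\|w\|_\cV^2$
\[
\dot Y\le C1_I(1+\eps^{-2}Y)+C(Y+Y^3).
\]
By \eqref{en}, $Y(t)\le C+C\eps^2\sup_{[0,t]}Y^2$. A continuity argument bounds $Y$ for small $\eps$. On $[\tau/2,\tau]$ we then have $\dot Y\le CY$, so that $Y(\tau)\le C\int_{\tau/2}^\tau Y\le C\eps^2$.
\end{proof}

For $g\in C_c^\infty(\omega)^d$ write $\PP g=g-\nabla q_g$ with $\int_\Omega q_g=0$. The fields $\PP g$ are smooth, divergence free, tangent to $\Gamma$, and potential outside the support of $g$.

\begin{lemma}[Potential flows]\label{runge}
(i) For every $x_0\in\Omega$, the vectors $\PP g(x_0)$ fill $\R^d$.

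(ii) The functions $c+q_g|_\Gamma$, $c\in\R$, are dense in $H^k(\Gamma)$ for every $k$.
\end{lemma}
\begin{proof}
(i) Suppose that $a\cdot\PP g(x_0)=0$ for all $g$. Take disjoint closed balls $D\subset\Omega$, centered at $x_0$, and $D'\subset\omega$. Let $\psi$ be a radial mollifier centered at $x_0$ and supported in $D$. For $g$ supported in $D'$, the mean value property gives $0=(\PP g,a\psi)=(g,\PP(a\psi))$. Write $\PP(a\psi)=a\psi-\nabla q$. The function $q$ is harmonic in the connected set $\Omega\setminus D$ and constant on $D'$, hence constant on $\Omega\setminus D$. Then $\nabla q$ has zero integral, and so does the compactly supported divergence free field $\PP(a\psi)$. Thus $a=0$.

(ii) Let $\mu\in H^{-k}(\Gamma)$ annihilate these functions. Let $\phi$ be a harmonic function with outward normal derivative $\mu$, in the sense of transposition \cite{LM}. For smooth $\mu$, Green's formula gives $\langle\mu,q_g\rangle=(\nabla\phi,\nabla q_g)=(\nabla\phi,g)$. The identity $\langle\mu,q_g\rangle=(\nabla\phi,g)$ extends to general $\mu$ by density. So $\nabla\phi=0$ in $\omega$. Hence $\phi$ is constant and $\mu=0$.
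\end{proof}

\subsection{The return method with slip}
\begin{lemma}\label{return}
There is a steering family with slip $\nabla_\Gamma h$, where $h$ is regular, vanishes for $\|y_0\|\le3r$, and vanishes for $t$ outside a compact subset of the interior of $J$.
\end{lemma}
\begin{proof}
\emph{Step 1. The impulse.} Let $y_1\in\cB_{2R}$ be the value at time $\tau/3$ of the free solution issued from $y_0$. By Lemma \ref{weak} and smoothing, it depends continuously on $y_0$ in every $C^k(\overline\Omega)$. By compactness, there is a $\cV$-orthogonal projection $\Pi$ onto a finite dimensional subspace of $\cV\cap C_c^\infty(\Omega)^d$ such that $\|y_1-\Pi y_1\|\le10r$ for all $y_0$. Put $y_2:=y_1-\chi_3\Pi y_1$. Then $\|y_2\|\le10r$ and $\|y_2\|_\cV\le2R$. Moreover $y_2-y_1$ is supported in a fixed compact set $K\subset\Omega$. By \eqref{short}, the free solution issued from $y_2$ satisfies
\begin{equation}\label{free}
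\|y(t)\|\le20r,\qquad\|y(t)\|_\cV\le4R\qquad\text{for }t\le\tau .
\end{equation}

\emph{Step 2. The carrying flow.} Join a point $x\in K$ to $\omega$ by a smooth path in $\Omega$ which is stationary near its ends. By Lemma \ref{runge}(i) and a partition of unity in time, this path is a trajectory of a smooth field of the form $\PP g(s)$, compactly supported in time. The flow of this field carries a neighborhood of $x$ into a compact subset of $\omega$. We run the field, pause, and run it backwards.

Cover $K$ by finitely many such neighborhoods, and let $(\psi_i)$ be a subordinate partition of unity. Concatenating the loops and rescaling time, we get a field $Z(s)=\PP g(s)$ with $g\in C_c^\infty((0,1)\times\omega)^d$. During the $i$-th pause, its flow maps $\operatorname{supp}\psi_i$ into $\omega$. Let $\Psi_s$ be the flow of $X:=\chi_2Z$. By the symmetry of each loop, $\Psi_s$ is the identity near $s=1$ for every value of $\chi_2$.

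\emph{Step 3. The approximate solution.} Let $\sigma_i(s)$ increase smoothly from $0$ to $1$ during the $i$-th pause. Transporting vector fields as one-forms, define
\[
\alpha(s):=\Big((D\Psi_s)^{-T}\Big(u_e+y_1+\sum_i\sigma_i(s)\psi_i\,(y_2-y_1)\Big)\Big)\circ\Psi_s^{-1}.
\]
Then $\alpha=0$ on $\Gamma$, $\alpha=u_e+y_1$ near $s=0$, and $\alpha=u_e+y_2$ near $s=1$. Put $\mathcal L_X\alpha:=(X\cdot\nabla)\alpha+(DX)^T\alpha$. Since $y_2\neq y_1$ forces $\chi_2=1$, the field $(\partial_s+\mathcal L_X)\alpha$ is supported in $\omega$.

Write $\PP\alpha=\alpha-\nabla q$ with $\int_\Omega q=0$. We have $\mathcal L_X\nabla q=\nabla(X\cdot\nabla q)$, and $\mathcal L_X=\cQ(X,\cdot)$ wherever $X$ is potential. Hence $\partial_s\PP\alpha+\cQ(X,\PP\alpha)$ is a gradient plus a field supported in $\omega$. The same holds for $\partial_sX+(X\cdot\nabla)X$ and for $\Delta X$. On $I:=[\tau/3,\tau/3+\eps]$ let
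\[
u_a(t):=\eps^{-1}X(s)+\PP\alpha(s),\qquad s=(t-\tau/3)/\eps .
\]
Before and after $I$, let $u_a-u_e$ be the free solution issued from $y_0$ and from $y_2$ respectively. On $I$ we get $\NS(u_a)\equiv f+\cR$, where $f$ is regular and supported in $\omega$, and $\cR=-\Delta\PP\alpha+(\PP\alpha\cdot\nabla)\PP\alpha-f_e$ is bounded. The trace of $u_a$ is $\nabla_\Gamma h$ with $h=-(\eps^{-1}\chi_2q_g+q)|_\Gamma$. Both $f$ and $h$ vanish when $\chi_2=0$, and near the ends of $I$.

Since $|\nabla u_a|\le C/\eps$ on $I$, equation \eqref{weq} gives $\frac d{dt}\|w\|^2+2\|w\|_\cV^2\le C\eps^{-1}\|w\|^2+C\eps$ there. As $|I|=\eps$, \eqref{en} follows. For small $\eps$, Lemma \ref{rem} and \eqref{free} give \eqref{goal}.
\end{proof}

\subsection{Steady streaming}
For a tangent field $\xi$ on $\Gamma$, let $\nabla_\xi\xi$ be its covariant derivative along itself, and set
\begin{equation}\label{Sigma}
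\Sigma(\xi):=-\tfrac14\nabla_\xi\xi-\tfrac12\,\xi\dv_\Gamma\xi .
\end{equation}
This is the classical streaming velocity of a standing oscillation \cite{Nyb,Ril}. For $d=2$ it is Rayleigh's law $-\frac34\xi\xi'$. The important point in the next lemma is that $c_0$ does not depend on the given family, so that the lemma can be iterated.

\begin{lemma}\label{stream}
There is $c_0=c_0(\Omega)>0$ with the following property. Let $g$ be regular, supported in $\omega$, and zero for $\|y_0\|\le2r$. Assume that $\xi:=\PP g$ satisfies $|\xi|\le c_0$. If there is a steering family with slip $b$, then there is one with slip $b-\Sigma(\xi)$.
\end{lemma}

\begin{proof}
Let $(f,b)$ be the given family and $v$ the corresponding solution. It is bounded in $C^k(J\times\overline\Omega)$ for all $k$, and the constants $C$ below may depend on these bounds. We add to $v$ the oscillation $\eps^{-1}\xi\cos(t/\eps^2)$ and its boundary layer. The layer is described with the slow variable ranging over the collar, as in \cite{IS}.

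\emph{Step 1. Profiles.} An interior profile is a smooth function of $(t,x,\theta)$ which is a trigonometric polynomial in $\theta$. A layer profile $W$ depends in addition on $z\ge0$, is supported in the collar, and decays rapidly in $z$ together with all its derivatives. Profiles are evaluated at $\theta=t/\eps^2$ and $z=\varrho(x)/\eps$, and for a layer profile the result is written $[W]$. We denote by $\overline W$ the mean in $\theta$, and we put $\widetilde W:=-\int_z^\infty W\,dz'$ and $W_{\tan}:=W-(W\cdot n)n$. We use three facts.

(A) If $W\cdot n=0$, the field
\[
\eps\dv[\widetilde W\otimes n-n\otimes\widetilde W]=[W]+\eps[W^\sharp],\qquad W^\sharp:=\dv_x(\widetilde W\otimes n-n\otimes\widetilde W),
\]
is divergence free, and $n\cdot W^\sharp=-\dv_x\widetilde W$. On $\Gamma$ we have $\dv_x\widetilde W=\dv_\Gamma\widetilde W$, which has zero integral. So there is a harmonic function $\pi_W$ of zero mean with $\partial_n\pi_W=\dv_x\widetilde W|_{z=0}$. Then
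\[
\cT W:=[W]+\eps[W^\sharp]+\eps\nabla\pi_W
\]
is divergence free. Its trace is $W|_{z=0}+\eps\gamma(W)$, where $\gamma(W):=W^\sharp|_{z=0}+\nabla\pi_W$ is tangent to $\Gamma$.

(B) For a scalar layer profile $a$, one has $[an]\equiv-\eps[\nabla_x\widetilde a]$.

(C) Let $G$ be a tangential layer profile. Then $(\partial_\theta-\partial_z^2)W=-G$ has a tangential layer solution with any prescribed tangential value of $W-\overline W$ at $z=0$, $x\in\Gamma$. Indeed, each nonzero Fourier mode in $\theta$ has a decaying homogeneous solution. The mean is imposed by decay, and
\begin{equation}\label{mean}
\overline W|_{z=0}=\int_0^\infty z\,\overline G\,dz .
\end{equation}

\emph{Step 2. The approximate solution.} We look for
\begin{equation}\label{ansatz}
u_a=v+\eps^{-1}(\xi\cos\theta+\cT W_0)+\cT W_1+\eps(v_1+\ell+\cT W_2)+\eps^2(v_2+\cT W_3).
\end{equation}
The $W_j$ are tangential layer profiles, and we write $\pi_j:=\pi_{W_j}$. The interior profiles $v_1,v_2,\ell$ are divergence free and tangent to $\Gamma$, and $\ell$ does not depend on $\theta$. With $\varsigma:=e^{i\pi/4}$ and the cutoff $\chi$ of \eqref{lift}, we take
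\[
W_0:=-E\,\chi\,\xi_{\tan},\qquad E(\theta,z):=\operatorname{Re}e^{i\theta-\varsigma z},\qquad v_1:=-\sin\theta\;\PP\cQ(\xi,v).
\]
Then $(\partial_\theta-\partial_z^2)W_0=0$, and the terms of order $\eps^{-1}$ in \eqref{ansatz} cancel on $\Gamma$.

Write $u_a=u_I+u_L$, where $u_L$ collects the terms in square brackets. Then
\begin{equation}\label{split}
\NS(u_a)=\NS(u_I)+(\partial_t-\Delta)u_L+(u_a\cdot\nabla)u_L+(u_L\cdot\nabla)u_I .
\end{equation}
For a smooth field $a$ tangent to $\Gamma$ we have $a\cdot n=\varrho a^\flat=\eps za^\flat$ with $a^\flat$ smooth. Applying this to $\xi,v,v_1,\ell$, we get
\[
u_a\cdot n=\nu+\eps\nu_1+O(\eps^2(1+z)),
\]
where
\[
\nu:=z\xi^\flat\cos\theta+\partial_n\pi_0-\dv_x\widetilde W_0,\qquad \nu_1:=zv^\flat+\partial_n\pi_1-\dv_x\widetilde W_1 .
\]
So the last three terms of \eqref{split} add up to
\[
\eps^{-2}\big[(\partial_\theta-\partial_z^2)W_1+G_1\big]+\eps^{-1}\big[(\partial_\theta-\partial_z^2)W_2+G_2\big]
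\]
plus finitely many layer profiles multiplied by nonnegative powers of $\eps$. Here
\begin{equation}\label{G1}
\begin{aligned}
G_1={}&\big((\xi\cos\theta+W_0)\cdot\nabla_x\big)W_0+\cos\theta\,(W_0\cdot\nabla)\xi+\nu\,\partial_zW_0\\
&+(\partial_\theta-\partial_z^2)W_0^\sharp-(2n\cdot\nabla_x+\Delta\varrho)\partial_zW_0,
\end{aligned}
\end{equation}
and $G_2$ is a layer profile determined by $v,\xi,W_0,W_1$. By (B), the normal part of $G_1$ can be moved into $G_2$. The normal part of the resulting $G_2$ can then be moved into the terms of order one.

Using (C), we solve $(\partial_\theta-\partial_z^2)W_j=-(G_j)_{\tan}$ for $j=1$ and then for $j=2$, with the conditions at $z=0$, $x\in\Gamma$,
\[
W_1-\overline{W_1}=-\gamma(W_0),\qquad W_2-\overline{W_2}=-v_1-\gamma(W_1)+\overline{\gamma(W_1)} .
\]
Both right hand sides have zero mean. Note that $W_0$ and $W_1$ depend on $\xi$ only. We let $\ell$ be the lift \eqref{lift} of $-\overline{W_2}|_{z=0}-\overline{\gamma(W_1)}$.

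We turn to $\NS(u_I)$. The field $\Xi:=\eps^{-1}\xi\cos\theta+\nabla\pi_0+\eps\nabla\pi_1$ has the form $\eps^{-1}g\cos\theta+\nabla\phi$. Hence $(\partial_t-\Delta)\Xi+(\Xi\cdot\nabla)\Xi\equiv f_\eps$, where
\[
f_\eps:=(\partial_t-\Delta)\big(\eps^{-1}g\cos(t/\eps^2)\big)+(\Xi\cdot\nabla)\Xi-(\nabla\phi\cdot\nabla)\nabla\phi .
\]
This force is regular and supported in the support of $g$. The remaining terms give
\begin{align*}
\NS(u_I)\equiv{}&f+f_\eps+\eps^{-1}\big(\partial_\theta v_1+\cos\theta\,\cQ(\xi,v)\big)\\
&+\big(\partial_\theta v_2+\cQ(\nabla\pi_0,v)+\cos\theta\,\cQ(\xi,v_1+\ell)\big)+O(\eps).
\end{align*}
The first parenthesis is a gradient by the choice of $v_1$. The profile $\cQ(\nabla\pi_0,v)+\cos\theta\,\cQ(\xi,v_1+\ell)$ has zero mean in $\theta$. We take for $-v_2$ the zero mean primitive of its Leray projection, and then the second parenthesis is a gradient too.

Finally, let $W_3:=(1-z)e^{-z}a$, where $a$ is a tangential extension of $-(v_2+\gamma(W_2))|_\Gamma$ supported in the collar. Since $\widetilde W_3=ze^{-z}a$ vanishes at $z=0$, we have $\gamma(W_3)=0$.

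All the correctors vanish at times when $\xi$ and its time derivatives vanish, so $u_a=v$ outside $J$. Hardy's inequality gives $\|[W]\|_{\cV'}\le C\|\varrho[W]\|\le C\eps$ for any layer profile. We have thus obtained
\begin{equation}\label{resid}
u_a|_\Gamma=b+\overline{W_1}|_{z=0},\qquad\NS(u_a)\equiv f+f_\eps+\cR,\qquad\|\cR\|\le C,\quad\|\cR\|_{\cV'}\le C\eps .
\end{equation}
Moreover $|u_a|+\varrho|\nabla u_a|\le C/\eps$ on $J$.

\emph{Step 3. The new slip.} On $\Gamma$, the condition $\dv\xi=0$ gives $\xi^\flat=-\dv_\Gamma\xi$. Therefore
\[
\nu=-\dv_\Gamma\xi\int_0^z(\cos\theta-E)\,dz'.
\]
The second line of \eqref{G1} has zero mean. On $\Gamma$, the tangential part of the first line is
\[
(E^2-2E\cos\theta)\,\nabla_\xi\xi+\Big(\partial_zE\int_0^z(\cos\theta-E)\,dz'\Big)\,\xi\dv_\Gamma\xi .
\]
The means of the two coefficients are
\[
\tfrac12e^{-\sqrt2z}-\operatorname{Re}e^{-\varsigma z}\qquad\text{and}\qquad\tfrac12\operatorname{Re}\big((i-\varsigma z)e^{-\varsigma z}\big).
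\]
Since $\varsigma^2=i$, their integrals against $z\,dz$ are $\frac14$ and $\frac12$. By \eqref{mean}, $\overline{W_1}|_{z=0}=-\Sigma(\xi)$.

\emph{Step 4. Stability.} It remains to prove \eqref{en} on $I=J$. On $J$ we have
\[
\nabla u_a=\eps^{-2}[\partial_zW_0]\otimes n+\eps^{-1}\cos\theta\,\nabla\xi+O(1/\varrho).
\]
Since $z^2|\partial_zE|\le2$, the first term is bounded by $2c_0/\varrho^2$. We choose $c_0:=1/(8C_H^2)$. Let $S(t)$ be the bounded symmetric operator on $\cH$ with $(Sw,w)=((w\cdot\nabla)\xi,w)$. Testing \eqref{weq} with $w$, and using Hardy's inequality and \eqref{resid}, we get
\begin{equation}\label{e1}
\frac12\frac d{dt}\|w\|^2+\frac34\|w\|_\cV^2\le-\eps^{-1}\cos\theta\,(Sw,w)+C(\|w\|+\eps)\|w\|_\cV .
\end{equation}

The large term oscillates, and we remove it by modifying the energy. Let $\Pi_\eps$ be the spectral projection of $A$ on $[0,\eps^{-2}]$, and let $S_\eps:=\Pi_\eps S\Pi_\eps$. Then
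\[
|((S-S_\eps)w,w)|\le C\eps\|w\|\|w\|_\cV,\qquad\|S_\eps w\|+\eps\|S_\eps w\|_\cV\le C\|w\| .
\]
From \eqref{weq} and $\|\cQ(u_a,w)\|\le C\eps^{-1}\|w\|_\cV$ we deduce
\[
\eps|(\dot w,S_\eps w)|\le C\|w\|\big(\|w\|_\cV+\|w\|_\cV^2+\eps\big).
\]
The energy $\mathcal E:=\frac12\|w\|^2+\eps\sin\theta\,(S_\eps w,w)$ is equivalent to $\|w\|^2$ for small $\eps$. Differentiating $\eps\sin\theta$ produces $\eps^{-1}\cos\theta\,(S_\eps w,w)$, which cancels the large term of \eqref{e1} up to $C\|w\|\|w\|_\cV$. Thus
\[
\dot{\mathcal E}+\Big(\frac12-C\|w\|\Big)\|w\|_\cV^2\le C\mathcal E+C\eps^2 .
\]
Since $w$ starts from $0$, Gronwall's lemma and a continuity argument give \eqref{en}. By Lemma \ref{rem}, $\|u(\tau)-v(\tau)\|_\cV\le C\eps$. So $(f+f_\eps,\,b-\Sigma(\xi))$ is a steering family once $\eps$ is fixed small enough.
\end{proof}

\subsection{Proof of Proposition \ref{steer}}
We start from the family $(f,\nabla_\Gamma h)$ of Lemma \ref{return}, with solution $v$.

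\emph{Step 1. Decomposition of the slip.} If $\xi$ is a surface gradient, then $\nabla_\xi\xi=\frac12\nabla_\Gamma|\xi|^2$. So \eqref{Sigma} gives, for finitely many functions $\phi_j$ on $\Gamma$,
\begin{equation}\label{tensor}
\sum_j\Sigma(\nabla_\Gamma\phi_j)=-\tfrac12\dv_\Gamma\mathsf S+\tfrac18\nabla_\Gamma\operatorname{tr}\mathsf S,\qquad\mathsf S:=\sum_j\nabla_\Gamma\phi_j\otimes\nabla_\Gamma\phi_j .
\end{equation}
For $\mathsf S=a^2\,\mathrm{Id}_\Gamma$ the right hand side is $-\frac{5-d}8\nabla_\Gamma a^2$. This equals $\nabla_\Gamma h$ for the regular function
\[
a:=\chi_1(y_0)\,\chi_0(t)\Big(C_*-\frac{8h}{5-d}\Big)^{1/2},
\]
where $C_*$ is a large constant and $\chi_0$ is smooth, supported in $J$, and equal to $1$ on the time support of $h$.

Following Nash \cite{Nash}, take for the $\phi_j$ the $2d$ functions $\mu^{-1}a\cos(\mu x_i)$ and $\mu^{-1}a\sin(\mu x_i)$, $1\le i\le d$. Then
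\[
\mathsf S=a^2\,\mathrm{Id}_\Gamma+d\mu^{-2}\,\nabla_\Gamma a\otimes\nabla_\Gamma a .
\]
We first take $\mu$ large. We then project the $\phi_j$ orthogonally in $H^k(\Gamma)$, with $k$ large, onto a large finite dimensional subspace of the space in Lemma \ref{runge}(ii). The projections converge uniformly in $(t,y_0)$, together with their time derivatives, by compactness. For any $\eps>0$ we obtain in this way regular fields $g_j$, supported in $\omega$ and zero for $\|y_0\|\le2r$, such that
\[
b':=\sum_{j=1}^{2d}\Sigma(\PP g_j)\qquad\text{satisfies}\qquad\|\ell(b'-\nabla_\Gamma h)\|_{C^2(J\times\overline\Omega)}\le\eps .
\]
Apply Lemma \ref{rem} to $u_a:=v+\ell(b'-\nabla_\Gamma h)$ on $I=J$. Here $\nabla u_a$ is bounded and $\cR=O(\eps)$, so \eqref{en} is the usual energy estimate. Hence $(f,b')$ is a steering family for small $\eps$.

\emph{Step 2. Removal of the slip.} Choose an integer $M$ with $|\PP g_j|\le c_0\sqrt M$ for all $j$. Since $\Sigma$ is quadratic, $b'$ is the sum of $2dM$ terms $\Sigma(\PP g_j/\sqrt M)$. Applying Lemma \ref{stream} $2dM$ times, we get a steering family with zero slip. Let $f(t;y_0)$ be its control.

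\emph{Step 3. Finitely many parameters.} For $m\in\R^N$, let $\hat m$ be the nearest point of the compact convex set $X_N\cB_R$. Then $|\hat m|\le|m|$. The map $(t,m)\mapsto f(t;\sum_i\hat m_ie_i)$ is bounded and uniformly continuous, and it vanishes if $t\notin J$ or $|m|\le2r$. Mollifying it gives a bounded Lipschitz map $\mathbf f$ that satisfies (i). For $N$ large and a fine mollification, $\mathbf f(t,X_Ny_0)$ is arbitrarily close to $f(t;y_0)$ in $\cU$, uniformly in $t$ and $y_0$. Lemma \ref{weak}, the compactness of $\cB_R$ and \eqref{goal} then give (ii). \qed

\section{Small-time global stabilization}\label{sec-glob}
Theorem \ref{main} is obtained by iterating the following statement.

\begin{proposition}[Enlarging the basin]\label{ext}
Let $U$ be admissible and stabilize $\cB_R$ in time $T$. For every $\tau>0$ there is an admissible law that coincides with $U$ on $\cG:=\cO_U(\cB_R)$ and stabilizes $\cB_{R+1}$ in time $T+5\tau$.
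\end{proposition}

The new law works as follows. Away from $\cG$ it pushes forward one coordinate $s$ of the state, the clock. As long as $s<2$, the rest of the state essentially obeys the old law. Once $s=2$, the clock itself keeps the state away from $\cG$, so it keeps running. The low modes are then copied into $N$ further coordinates $m$, and the control of Proposition \ref{steer} is played. The mechanism is switched off near the origin. This is harmless because $\mathbf f(\cdot,m)=0$ for small $m$.

\subsection{On the choice of constants}
We use Lemma \ref{adm} to make the following choices, in this order.
\begin{itemize}
\item Let $G:=\sup\|U\|$, and let $R_1\ge R+1$ be such that $\cG\subset\cB_{R_1}$. The set $\cG$ is compact in $\cH$, forward invariant, and stabilized by $U$ in time $T$.
\item Take $\eta\in(0,1)$ such that $U$ stabilizes $\cD:=\cB_{5R_1}\cap\{\|y\|\le\eta\}$ in time $\tau$.
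\item Take $0<\tau_1\le\min\{\tau,\tau_*(2R_1,G)\}$ with $G\tau_1\le\eta/4$.
\item Let $r,N,\mathbf f$ be given by Proposition \ref{steer} for $R_1,\eta,\tau_1$. We decrease $r$ and then increase $N$, with $\mathbf f$ ignoring the new variables, so that
\begin{equation}\label{rN}
r\le\eta/8,\qquad\|y\|\le|X_Ny|+r\quad\text{on }\cB_{R_1}.
\end{equation}
\item Let $M_1\ge5R_1$ be a bound in $\cV$ for $\cO_U(\cD)$ and for the solutions in Proposition \ref{steer}(ii).
\item Take $0<r_1\le r/8$ such that $U$ stabilizes $\cD_1:=\cB_{M_1}\cap\{\|y\|\le2r_1\}$ in time $\tau$, with orbits in $\{\|y\|\le r/4\}$. Let $M_2\ge M_1$ be a bound in $\cV$ for $\cO_U(\cD_1)$.
\end{itemize}
The last parameter is a large frequency $k$. Constants $C$ do not depend on it.

\subsection{Feedback design}
Fix nonzero functions $\zeta_0,\dots,\zeta_N\in C_c^\infty(\omega)$ with disjoint supports. Let $\nabla^\perp:=(-\partial_2,\partial_1)$, with a third component $0$ if $d=3$. Let $\varphi_j$ be the field $\nabla^\perp(\zeta_j\cos kx_1)$ divided by its $L^2$ norm, which is of order $k$. The $\varphi_j$ are orthonormal, divergence free and supported in $\omega$. Differentiation gives $A\varphi_j=k^2\varphi_j+\psi_j$ with
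\begin{equation}\label{quasi}
k\|\varphi_j\|_{\cV'}+\|\varphi_j\|_{L^\infty}+k^{-1}\|\nabla\varphi_j\|_{L^\infty}+\|\psi_j\|_{\cV'}+k^{-1}\|\psi_j\|\le C_1 .
\end{equation}
Put $\kappa:=C_1R_1/k$. For $y\in\cH$ we define
\[
a_j:=\kappa^{-1}(y,\varphi_j),\qquad s:=a_0,\qquad m:=(a_1,\dots,a_N),\qquad z:=y-\kappa\sum_{j=0}^Na_j\varphi_j .
\]
On $\cB_{R_1}$, and in particular on $\cG$, we have $|a_j|\le1$. Hence
\begin{equation}\label{far}
\dist_\cH(y,\cG)\ge\kappa(s-1).
\end{equation}

Choose Lipschitz functions $\vartheta,\iota,\gamma$ with values in $[0,1]$ such that:
\begin{itemize}
\item $\vartheta(s)=1$ on $[3,3+\tau_1]$, and $\vartheta(s)=0$ outside $(5/2,\,3+\tau_1+1/k)$;
\item $\iota(m)=0$ for $|m|\le r/2$, and $\iota(m)=1$ for $|m|\ge r$;
\item $\gamma=0$ on $[0,r_1]$, and $\gamma=1$ on $[2r_1,+\infty)$.
\end{itemize}
We define the main part of the control, the switch, and the desired velocities of the clock and of the memory by
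\begin{align*}
\widehat U(y)&:=\big(1-\vartheta(s)\iota(m)\big)U(y)+\mathbf f(s-3,m),\\
\beta(y)&:=\min\{1,\kappa^{-1}\dist_\cH(y,\cG)\}\;\gamma(\|z\|+|m|),\\
\sigma_0&:=k(3-s)_++\min\{1,(6-s)_+\},\\
(\sigma_1,\dots,\sigma_N)&:=-k^2\big(1-\vartheta(s)\iota(m)\big)(m-X_Nz).
\end{align*}
The new law is
\begin{equation}\label{law}
U^{(k)}(y):=\widehat U(y)+\beta(y)\sum_{j=0}^N\Big(\kappa\sigma_j-\big\langle F(y)+B\widehat U(y),\varphi_j\big\rangle\Big)\varphi_j .
\end{equation}
After integration by parts, $\langle F(y),\varphi_j\rangle$ is a continuous quadratic polynomial on $\cH$. So $U^{(k)}$ is continuous on $\cH$, bounded on bounded sets, and locally Lipschitz away from $0$. It coincides with $U$ on $\cG$ and on a neighborhood of $0$. It is thus admissible except for global boundedness, which plays no role in Lemma \ref{adm} and will be restored at the end.

\subsection{Proof of Proposition \ref{ext}}
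We claim that $U^{(k)}$ stabilizes $\cB_{R+1}$ in time $T':=T+5\tau$ for large $k$. Suppose not. Then, along a sequence $k\to\infty$, there are $U^{(k)}$-solutions $y$ starting in $\cB_{R+1}$ that do not reach $0$ by time $T'$. We omit the index $k$ and extract subsequences freely. In particular $y(0)\rightharpoonup v_0$ in $\cV$, and hence $z(0)\rightharpoonup v_0$.

Let $M>R_1$ be a constant, to be fixed in Step 4. Let $t^*$ be the smaller of $T'$ and the first time at which $\|y\|_\cV=M$. We work on $[0,t^*]$. The symbols $O$ and $o$ are uniform on this interval and may depend on $M$. Note that $a_j=O(1)$ and $\|z\|_\cV=O(1)$.

\medskip\noindent\emph{Step 1. The equations for $s$, $m$ and $z$.} By \eqref{quasi},
\begin{equation}\label{coef}
\big\langle F(y)+B\widehat U(y),\varphi_j\big\rangle=-k^2\kappa a_j+O(1).
\end{equation}
Since $B\varphi_j=\varphi_j$, formula \eqref{law} gives
\begin{align}
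\dot s&=\beta\sigma_0-(1-\beta)k^2\big(s+O(1/k)\big),\label{seq}\\
\dot m&=-\beta k^2(1-\vartheta\iota)(m-X_Nz)-(1-\beta)k^2\big(m+O(1/k)\big).\label{meq}
\end{align}
For large $k$ these equations have two consequences, whatever the values of $\beta$.
\begin{itemize}
\item[(a)] One has $-1\le s\le6$, and $|m(t)|\le\max\{|m(t')|,\ \sup_{[t',t]}\|z\|+o(1)\}$ for $t'\le t$.
\item[(b)] If $\vartheta\iota=0$ and $\|z\|=o(1)$ on an interval whose length is bounded below, then $m=o(1)$ on it, apart from an initial portion of length $1/k$.
\end{itemize}

The second term of \eqref{law} does not act on $z$. Put $w:=y-z=\kappa\sum_ja_j\varphi_j$, and use \eqref{coef} to cancel the terms in $k^2$. We get
\begin{equation}\label{zeq}
\dot z=F(z)+B\widehat U(y)+h,
\end{equation}
where
\[
h=-\kappa\sum_ja_j\psi_j-\PP\cQ(u_e+z,w)-\cN(w)+\sum_jO(1)\,\varphi_j .
\]
Here $\|w\|_{L^\infty}=O(1/k)$ and $\|\nabla w\|_{L^\infty}=O(1)$. With \eqref{quasi}, this gives $\|h\|=O(1)$ and $\|h\|_{\cV'}=O(1/k)$. So $h\to0$ weakly-$*$ in $L^\infty(\cH)$, and $X_N\dot z=O(1)$. Moreover $U(y)-U(z)=o(1)$, because $U$ is uniformly continuous for the $\cH$-norm on balls of $\cV$.

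Lemma \ref{weak} therefore applies to $z$, after a shift in time, on two kinds of intervals: those where $\widehat U(y)=U(y)$ outside a set of measure $o(1)$, and those where $\widehat U(y)$ converges weakly-$*$. We then say that $z$ \emph{follows} the limit solution.

\medskip\noindent\emph{Step 2. Before capture.} Let $t^c$ be the first time at which $\|z\|+|m|\le2r_1$, and let $t^c:=t^*$ if there is no such time. In this step all intervals are intersected with $[0,t^c]$, where $\gamma=1$ if $t^c>0$. We show that $z$ follows at most three consecutive solutions lying in $\cB_{M_1}$, and that
\begin{equation}\label{tc}
t^c\le T+2\tau+o(1).
\end{equation}

Initially $|s|\le1$. If $s$ reaches $2$, then from that time on $\beta=1$ and $\dot s=\sigma_0\ge0$, by \eqref{far} and \eqref{seq}. The clock then reaches $3$ after a time $o(1)$. Let $t^1$ be the first time at which $s=3$, and let $t^1:=t^c$ if this does not happen before $t^c$. We have $s=3+t-t^1$ on $(t^1,t^1+\tau_1]$, and $\vartheta(s)=0$ after $t^1+\tau_1+1/k$.

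\smallskip\emph{Waiting.} On $[0,t^1]$ we have $\widehat U(y)=U(y)$ except during a time $o(1)$. So $z$ follows the $U$-solution $v$ issued from $v_0$, on any compact interval where $v$ exists.

If $v_0\notin\cG$, then $v$ stays at a positive distance from $\cG$ on a fixed time interval. There $\beta=1$, which gives $t^1=o(1)$. If $v_0\in\cG$, then $v$ stays in $\cG$ and vanishes after time $T$. Were $t^1-T$ bounded below by a positive constant, (b) would give $\|z\|+|m|=o(1)$ at a time before $t^1\le t^c$, which is impossible. In both cases,
\[
t^1\le T+o(1),\qquad z(t^1)\rightharpoonup v_1\in\cB_{R_1}.
\]

\smallskip\emph{Writing and playing.} Suppose that $t^1<t^c$. The clock spends a time at least $1/(2k+2)$ in $[2,5/2]$. During that time $\dot m=-k^2(m-X_Nz)$, so $m-X_Nz=o(1)$ when $s=5/2$. While $s\in[5/2,3]$, which lasts a time $o(1)$, we have $\frac d{dt}|m-X_Nz|\le|X_N\dot z|=O(1)$. Therefore
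\[
m(t^1)\longrightarrow X_Nv_1 .
\]
On $[t^1,t^1+\tau_1]$ we have $\vartheta=\beta=1$, so $\dot m=0$ whenever $|m|\ge r$. There are two cases.
\begin{itemize}
\item If $|m(t^1)|\ge r$, then $m$ is constant and $\widehat U(y)=\mathbf f(t-t^1,m(t^1))$. So $z$ follows the solution of Proposition \ref{steer} issued from $v_1$, which ends in $\cD$.
\item If $|m(t^1)|<r$, then $|m|\le r$ throughout. So $\mathbf f=0$ and $\|\widehat U(y)\|\le G$, and $z$ follows a solution issued from $v_1$ with a force bounded by $G$. By \eqref{rN}, $\|v_1\|\le2r$. By \eqref{short}, this solution stays in $\cB_{2R_1}$ and its norm in $\cH$ is at most $2(2r+G\tau_1)\le\eta$. So it also ends in $\cD$.
\end{itemize}

\smallskip\emph{Returning to the old law.} After $t^1+\tau_1+1/k$ we have $\widehat U(y)=U(y)$. So $z$ follows a $U$-solution issued from $\cD$, which vanishes after a time $\tau$. By (b), $t^c\le t^1+\tau_1+\tau+o(1)$. This proves \eqref{tc}.

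\medskip\noindent\emph{Step 3. After capture.} Suppose that $t^c<t^*$. By Step 2, $z(t^c)$ converges weakly to a point of $\cD_1$. As long as $|m|\le r/2$, we have $\iota=0$ and $\mathbf f=0$, so that $\widehat U(y)=U(y)$ whatever the value of the clock. During this time $z$ follows an orbit in $\cO_U(\cD_1)$, and so $\|z\|\le r/4+o(1)$. By (a), $|m|\le r/4+o(1)$ as well. Hence $|m|$ never reaches $r/2$, and this description holds on all of $[t^c,t^*]$. The limit orbit vanishes after a time $\tau$, so (b) gives
\begin{equation}\label{small}
\|z\|+|m|=o(1)\qquad\text{on }[t^c+2\tau,\,t^*].
\end{equation}

\medskip\noindent\emph{Step 4. Conclusion.} On $[0,t^*]$, $z$ has followed at most four consecutive solutions, all lying in $\cB_{M_2}$. By \eqref{follow}, on each piece the distance in $\cV$ between $z$ and the limit exceeds its initial value by at most $o(1)$. Thus
\[
\|z\|_\cV\le M_2+\|z(0)-v_0\|_\cV+o(1).
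\]
We also have $\kappa\|\varphi_j\|_\cV\le C$ and $|a_j(0)|\le1$. Together with (a), this gives $\|y\|_\cV\le M_3+o(1)$ on $[0,t^*]$, where $M_3$ depends neither on $M$ nor on the subsequence. We fix $M>\max\{M_3,R_1\}$. Then $t^*=T'$ for large $k$.

By \eqref{tc}, Step 3 applies. By \eqref{small}, on $[T'-\tau/2,T']$ we have $\beta=0$ and $\widehat U(y)=U(y)$. There $y$ is an exact $U$-solution, it lies in $\cB_M$, and $\|y\|=o(1)$. Lemma \ref{adm}(ii) gives $y(T')=0$ for large $k$. This contradiction proves the claim.

Fix such a $k$. The orbits of $\cB_{R+1}$ under $U^{(k)}$ are bounded and contain $\cG$. We multiply $U^{(k)}$ by a cutoff function of $\|y\|$ equal to $1$ on a neighborhood of these orbits. The resulting law is admissible and has the required properties. \qed

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{adm}(ii), $U_0$ stabilizes some ball $\cB_{R_0}$ in time $T/2$. We apply Proposition \ref{ext} repeatedly, with $5\tau=2^{-j-2}T$ at step $j\ge0$. This gives admissible laws $U_j$ such that $U_j$ stabilizes $\cB_{R_0+j}$ in time $T$, and
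\[
U_{j+1}=U_j\quad\text{on }\cG_j:=\cO_{U_j}(\cB_{R_0+j}).
\]
The $U_j$-solutions starting in $\cB_{R_0+j}$ are therefore $U_{j+1}$-solutions. So the sets $\cG_j$ increase, and their union is $\cV$. We define
\[
U:=U_j\quad\text{on }\cG_j .
\]
On each ball of $\cV$, $U$ coincides with some $U_j$. This gives the regularity of $U$ and the uniqueness of strong solutions.

For $y_0\in\cB_{R_0+j}$, the $U_j$-solution stays in the bounded set $\cG_j$. It is thus the closed-loop solution for $U$, it is global, and it vanishes for $t\ge T$. The continuity of the flow follows from Lemma \ref{weak}. This proves (i) and (ii). Continuity at $y_0=0$, uniformly on $[0,T]$, together with (ii) gives (iii). \qed

\subsection{Proof of Theorem \ref{robust}}
We may assume $\delta\le R$. Let $M_0$ be a bound in $\cV$ for the unperturbed orbits of $\cB_R$, and let $M:=M_0+2R+1$. Choose $j$ with $U=U_j$ on $\cB_{M+1}$.

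Consider a sequence of perturbed solutions with data in $\cB_R$ and $\eta\to0$. Stop them at time $2T$, or earlier if their $\cV$-norm reaches $M$. They solve the equation for $U_j$ with the additional force
\[
\PP h+B\big(U_j(y+e)-U_j(y)\big),
\]
which tends to $0$ uniformly. By Lemma \ref{weak}, they eventually stay below the level $M$, and they tend to $0$ in $\cV$ uniformly for $t\in[T,2T]$.

Hence, for $\eta$ small, every perturbed solution starting in $\cB_R$ lies in $\cB_M$ for $t\le2T$, and in $\cB_\delta\subset\cB_R$ for $T\le t\le2T$. We conclude by restarting at the times $T,2T,3T,\dots$ \qed

\end{document}
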